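\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[ ]{Sampling in Uniformly Convex Spaces Without Extra Logarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper finds the sharp form of Rudelson's sampling inequality in
uniformly convex spaces. For $m$ functionals on a space with
2-uniform convexity constant $\lambda$, we replace the factor
$\lambda^5\sqrt{\log m}$ in the known inequality by
$\lambda\sqrt{\log(ed)}$, where $d\le m$ is an effective dimension,
and we show that the new factor cannot be improved. The proof codes
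each point by a list of corrections, stopping at each scale when a
suitable order statistic of the residuals is small, and charges the
corrections at all scales to a single budget. The result is generic:
it holds for squares of Lipschitz functions of linear forms on any
convex set that carries a strongly convex function. As a consequence,
$C\gamma^{-2}s\log(es)\log(eN/s)$ random rows of a bounded orthonormal
system of size $N$ form a restricted isometry of order $s$ and
accuracy $\gamma$. We illustrate the theory by computing the exact
order of the expected restricted isometry constant for Walsh--Hadamard
and Pauli measurements, and by sharpening uniform deviation bounds for
linear prediction with a smooth loss.
\end{abstract}

\section{Introduction}

This paper studies how many random measurements are needed to
reproduce a quadratic form uniformly over a convex set. After
symmetrization, the problem is to bound
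\begin{equation}\label{eq:problem}
\E\sup_{x\in K}\Big|\sum_{j=1}^m\eps_j v_j(x)^2\Big|,
\end{equation}
where $v_1,\dots,v_m$ are linear functionals of norm at most one and
$\eps_1,\dots,\eps_m$ are independent random signs. Write
$\sigma^2=\sup_{x\in K}\sum_j v_j(x)^2$. When $K$ is a Euclidean ball,
Rudelson (1999) showed that \eqref{eq:problem} is at most a constant
times $\sigma\sqrt{\log m}$. Many applications, however, call for other
sets. Sparse recovery leads to the $\ell_1$ ball, and low-rank recovery
to the ball of the trace norm. For these sets the known bounds carry
additional logarithmic factors, and the question has been which of
them are real.

We answer this question for every set that carries a strongly convex
function. If $K$ is the unit ball of a space with 2-uniform convexity
constant $\lambda$, our result is
\begin{equation}\label{eq:headline}
\E\sup_{x\in K}\Big|\sum_{j=1}^m\eps_j v_j(x)^2\Big|
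\le C\lambda\,\sigma\sqrt{\log(em/\sigma^2)},
\end{equation}
and this bound is attained, up to the constant, jointly in all of its
parameters. The proof describes each $x$ by a list of corrections that
brings an approximation progressively closer to $x$ on most of the
measurements. A correction of size $\delta$ lowers a nonnegative
potential by $\delta^2/2$. Since the same potential serves at every
scale, the descriptions at all scales together cost no more than the
worst description at a single scale.

Other methods for bounding \eqref{eq:problem} are available. For the
Euclidean ball, trace inequalities give sharp results, including
versions with an effective dimension (Ahlswede and Winter, 2002, Tropp,
2012, and Minsker, 2017), but they use the Euclidean structure in an
essential way. Gu\'edon and Rudelson (2007) and Gu\'edon et al.\ (2008)
treated uniformly convex spaces by majorizing measures. The latter
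paper obtains the factor $\lambda^4T_2\sqrt{\log m}$, where
$T_2\le C\lambda$ is the type 2 constant of the dual space, and so
$\lambda^5\sqrt{\log m}$ in general.\footnote{The power of $\lambda$
matters in applications. To treat $\ell_1^N$ one passes to a nearby
$\ell_p^N$ with $\lambda^2$ of order $\log N$, so each power of
$\lambda$ costs a factor $\log N$ in the sample size.} That approach
uses the geometry of the space once to bound covering numbers and again
to sum over scales. Our construction does both at once.

The best known instance of the problem is the restricted isometry
property, so we review it separately. Cand\`es and Tao (2006) showed
that of order $s\log^6N$ random rows of a Fourier matrix of size $N$
act almost isometrically on all $s$-sparse vectors. Rudelson and
Vershynin (2008) and Cheraghchi et al.\ (2013) reduced this to
$s\log^3s\log N$, Bourgain (2014) obtained $s\log s\log^2N$, and Haviv
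and Regev (2016) obtained $s\log^2s\log N$. For accuracy $\gamma$,
Brugiapaglia et al.\ (2021) proved the bound
$\gamma^{-2}s\log^2(s/\gamma)\log N$. In the other direction,
B\l{}asiok et al.\ (2019) showed that the Walsh--Hadamard matrix
requires of order $s\log s\log(N/s)$ rows over a wide range of $s$.
For $N\times N$ matrices of rank $s$, Liu (2011) showed that of order
$sN\log^6N$ Pauli measurements suffice. These are the best earlier
bounds of which we are aware, and they leave logarithmic gaps in both
settings.

Several ingredients of our proof come from earlier work. Zhang (2002)
bounded covering numbers at a fixed scale by counting the mistakes of
an online algorithm. The link between strong convexity and Rademacher
averages is in Kakade et al.\ (2008). Sorting the measurements into
classes according to the size of an approximation is the device of
Bourgain (2014) and Haviv and Regev (2016). The principle that
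convexity should be spent only once across scales underlies the
ellipsoid theorem of Talagrand (2021); see also van Handel (2018).
Finally, we replace a union bound by a change of measure, as in the
PAC-Bayesian method (McAllester, 1999, and Audibert and Bousquet, 2007).

The paper makes three contributions. First, it proves
\eqref{eq:headline}, in a form that allows general convex sets and
nonlinear measurements, and shows that it is sharp. Second, it derives
a sampling theorem, which extends the matrix Chernoff bound to these
sets. Third, it closes the gaps described above: for Walsh--Hadamard
and for Pauli measurements we find the order of the expected
restricted isometry constant in the dimension, the sparsity and the
sample size simultaneously.

Section 2 describes the coding procedure and states the main results.
Section 3 applies them to restricted isometries and to smooth losses,
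Section 4 concludes, and the Appendix contains all the proofs.
Throughout, $c$ and $C$ denote positive absolute constants that may
change from line to line, and $\log$ is the natural logarithm.

\section{Coding by Corrections: Analytical and Sampling Properties}

This section introduces the procedure, records its basic properties,
and then uses it to bound signed sums of squares and sampling errors.

\subsection{Coding by Corrections}
Let $(\X,\|\cdot\|)$ be a finite-dimensional real normed space, and let
$\|\cdot\|_*$ be the norm of its dual $\X^*$. We work under two
assumptions.

\medskip
\noindent\textbf{Assumption 1.} (Properties of $K$). \textit{The set
$K\subset\X$ is nonempty, compact and convex. There is a continuous
function $R:K\to[0,D^2]$ such that, for all $x,z\in K$ and
$\theta\in[0,1]$,}
\[
R((1-\theta)x+\theta z)\le(1-\theta)R(x)+\theta R(z)
-\tfrac12\theta(1-\theta)\|x-z\|^2 .
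\]

\noindent\textbf{Assumption 2.} (Properties of the measurements).
\textit{Each measurement has the form $f_j(x)=h_j(v_j(x))$, where
$\|v_j\|_*\le1$ and $h_j:\R\to\R$ is $1$-Lipschitz. For some $r>0$ we
have $|f_j|\le r$ on $K$ for all $j=1,\dots,m$.}
\medskip

The leading example is the unit ball of a uniformly convex space. We
say that $\X$ has \emph{convexity constant} $\lambda\ge1$ if
\begin{equation}\label{eq:uc}
\Big\|\frac{x+z}2\Big\|^2+\frac1{\lambda^2}\Big\|\frac{x-z}2\Big\|^2
\le\frac{\|x\|^2+\|z\|^2}2\qquad\text{for all }x,z\in\X .
\end{equation}
Then $R(x)=\lambda^2\|x\|^2/2$ satisfies the inequality in Assumption
1.\footnote{By \eqref{eq:uc}, the continuous function
$\theta\mapsto R(x+\theta(z-x))-\theta^2\|z-x\|^2/2$ is midpoint
convex, and hence convex.} On the unit ball we can thus take
$D^2=\lambda^2/2$, and for linear measurements we can take $r=1$.

For $w\in\X^*$ let
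\[
R^*(w):=\max_{z\in K}\{w(z)-R(z)\},
\]
and let $g(w)\in K$ be the maximizer, which is unique by Assumption 1.
Fix a reference level $\sigma\in(0,r\sqrt m]$, and put
\begin{equation}\label{eq:parameters}
d:=\frac{mr^2}{\sigma^2},\qquad L:=\log(ed),\qquad
\delta_n:=2^{-n}r,\qquad\eta_n:=\frac{16^{-n}}{d}\quad(n\ge0).
\end{equation}
We call $d\ge1$ the effective dimension.

To code a point $x\in K$, we start from $w=0$ and run stages
$n=1,2,\dots$ in turn, carrying $w$ over from each stage to the next.
Stage $n$ repeats the following two steps.
\begin{enumerate}
\item Sort the absolute residuals $|f_j(x)-f_j(g(w))|$ in decreasing
order. If the one of rank $\lfloor m\eta_n\rfloor+1$ is at most
$\delta_n$, end the stage.
\item Otherwise, draw $j$ uniformly from the indices whose absolute
residual exceeds $\delta_n$. Let $\tau\in\{-1,1\}$ be the sign of
$v_j(x-g(w))$, write down the correction $(j,\tau)$, and replace $w$
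by $w+\tau\delta_nv_j$.
\end{enumerate}
Let $\omega_n$ be the list of corrections made in stage $n$, and let
$k_n$ be its length. We call $\omega^n=(\omega_1,\dots,\omega_n)$ the
\emph{record} up to stage $n$, and write $Q_x$ for the law of the
records produced from $x$.

A record can be decoded without knowledge of $x$. For any $n$ finite
lists of pairs $(j,\tau)$, whether or not they come from a run of the
procedure, we define
\[
w^n:=\sum_{i=1}^n\delta_i\sum_{(j,\tau)\in\omega_i}\tau v_j,\qquad
y_j^n:=f_j(g(w^n)),\qquad y_j^0:=0 .
\]
We measure the complexity of a record by means of the reference law
\[
\Pi(\omega^n):=\prod_{i=1}^n\tfrac12(4m)^{-k_i}.
\]
There are $(2m)^k$ lists of length $k$, so $\Pi$ is a probability on
records of $n$ stages.

\medskip
\textbf{Remark 1.} (\emph{Infinite dimensions and complex scalars}).
None of our bounds involves the dimension of $\X$. They extend to
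infinite dimensions by restricting to the convex hulls of finite
subsets of $K$. Complex measurements are handled by treating real and
imaginary parts separately, as in Section 3. \qed

\subsection{Basic Analytical Properties of the Procedure}
We first collect three standard consequences of strong convexity.

\begin{proposition}[Basic properties of $R^*$]\label{prop:basic}
Under Assumptions 1 and 2 the following hold.
(1) For all $w,v\in\X^*$,
\[
R^*(w+v)\le R^*(w)+v(g(w))+\tfrac12\|v\|_*^2 .
\]
(2) For every $I\subset\{1,\dots,m\}$,
\[
\E\max_{z\in K}\sum_{j\in I}\eps_jv_j(z)\le D\sqrt{2|I|}.
\]
(3) Let $x\in K$, $w_0=0$ and $w_i=w_{i-1}+\alpha_iv_{j_i}$, where
$\alpha_i\,v_{j_i}(x-g(w_{i-1}))\ge\alpha_i^2$ for each $i$. Then
$\sum_i\alpha_i^2\le2D^2$.
\end{proposition}

Part (3) allows the step sizes to vary, and this is what lets all the
stages share one budget. Let $n_0$ be the least positive integer with
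$4^{n_0}\ge d$, so that
\begin{equation}\label{eq:n0}
n_0\le L,\qquad m\delta_{n_0}^2\le\sigma^2 .
\end{equation}
Define the cost of a record by
\[
H_n:=n\log2+\sum_{i=1}^nk_i\log(4/\eta_i).
\]

\begin{proposition}[Accuracy and cost of the records]\label{prop:code}
Under Assumptions 1 and 2, for every $x\in K$ and every run of the
procedure: (1) $\sum_{n\ge1}k_n\delta_n^2\le2D^2$, and in particular
every stage ends. (2) For all $n\ge0$,
\[
\#\{j:|f_j(x)-y_j^n|>\delta_n\}\le m\eta_n .
\]
(3) For all $n\ge1$, $Q_x(\omega^n)\le e^{H_n}\Pi(\omega^n)$.
(4) The costs satisfy
\begin{align}
&H_n\le n+6(n+L)D^2/\delta_n^2\qquad\text{for all }n\ge1,
\label{eq:single}\\
&\sum_{n=1}^{n_0}\delta_n^2H_n\le r^2+16LD^2.\label{eq:shared}
\end{align}
\end{proposition}

Inequality \eqref{eq:single} is the analogue of a covering number
bound at the single scale $\delta_n$. Summing it over the $n_0$ scales
would give a bound of order $L^2D^2$. Inequality \eqref{eq:shared}
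saves one factor of $L$: a given point can be expensive to describe at
some scale, but not at many scales at once.

\subsection{Sharp Bounds for Signed Sums of Squares}
We now state the main result of the paper. Let
\[
S(x):=\Big(\sum_{j=1}^mf_j(x)^2\Big)^{1/2}.
\]

\begin{proposition}[Uniform bound for signed sums of squares]
\label{prop:main}
Suppose that Assumptions 1 and 2 hold, and let $0<\sigma\le r\sqrt m$.
There is a nonnegative function $U$ of the signs, with
$\Pr(U>u)\le6e^{-u}$ for all $u\ge0$, such that simultaneously for all
$x\in K$,
\begin{equation}\label{eq:main}
\Big|\sum_{j=1}^m\eps_jf_j(x)^2\Big|
\le C\,(S(x)+\sigma)
\Big(D\sqrt{\log(emr^2/\sigma^2)}+r\sqrt{1+U}\Big).
\end{equation}
\end{proposition}

The right side depends on $x$ through $S(x)$ alone. The bound can
therefore be localized to any subset of $K$, convex or not, on which
$S$ is small. For linear measurements on a unit ball, taking
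expectations gives the following statement.

\begin{corollary}[Rudelson's inequality in uniformly convex spaces]
\label{cor:rudelson}
Let $\X$ have convexity constant $\lambda$, let $\|v_j\|_*\le1$, and
suppose that $0<\sigma\le\sqrt m$ and $\sum_jv_j(x)^2\le\sigma^2$
whenever $\|x\|\le1$. Then
\[
\E\sup_{\|x\|\le1}\Big|\sum_{j=1}^m\eps_jv_j(x)^2\Big|
\le C\lambda\,\sigma\sqrt{\log(em/\sigma^2)} .
\]
\end{corollary}

The next proposition shows that the convexity constant and the
logarithm do enter as a product.

\begin{proposition}[Sharpness]\label{prop:sharp}
Let $k\ge1$, $d\ge2$ and $\mu\ge\log d$ be integers. There are a space
and functionals that satisfy the hypotheses of Corollary
\ref{cor:rudelson} with $\lambda^2=k+1$, $\sigma^2=k\mu$ and
$m=d\sigma^2$, for which
\[
\E\sup_{\|x\|\le1}\Big|\sum_{j=1}^m\eps_jv_j(x)^2\Big|
\ge c\lambda\,\sigma\sqrt{\log(em/\sigma^2)} .
\]
\end{proposition}

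The restriction $\mu\ge\log d$ is natural. When it fails, the trivial
bound $\sigma^2$ is already as good as the bound in Corollary
\ref{cor:rudelson}.

\subsection{Sampling Properties}
We next let the measurements be random.

\begin{proposition}[Uniform sampling error]\label{prop:sampling}
Suppose that Assumption 1 holds, and that $f_1,\dots,f_m$ are
independent and identically distributed random functions that satisfy
Assumption 2 almost surely. Let $T\subset K$ and $0<\rho\le r$ be such
that $\E f_1(x)^2\le\rho^2$ for all $x\in T$. Define
\[
\Delta:=\sup_{x\in T}\Big|\frac1m\sum_{j=1}^mf_j(x)^2-\E f_1(x)^2\Big|,
\qquad
\Lambda_u:=D^2\log\frac{er^2}{\rho^2}+r^2(1+u).
\]
Then
\[
\E\Delta\le C\big(\rho\sqrt{\Lambda_0/m}+\Lambda_0/m\big),
\]
and for each $u>0$, with probability at least $1-e^{-u}$,
\[
\Delta\le C\big(\rho\sqrt{\Lambda_u/m}+\Lambda_u/m\big).
\]
\end{proposition}

Note that the sample size does not appear under the logarithm. The
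following special case is immediate.

\begin{corollary}[Chernoff bound in uniformly convex spaces]
\label{cor:chernoff}
Let $\X$ have convexity constant $\lambda$, and let $v_1,\dots,v_m$ be
independent copies of a random functional $v$ with $\|v\|_*\le1$.
Suppose that $0<\rho\le1$ and $\E v(x)^2\le\rho^2$ whenever
$\|x\|\le1$. If $\gamma\in(0,1)$, $u>0$ and
\[
m\ge C\gamma^{-2}\rho^{-2}\big(\lambda^2\log(e/\rho^2)+u\big),
\]
then, with probability at least $1-e^{-u}$,
\[
\sup_{\|x\|\le1}\Big|\frac1m\sum_{j=1}^mv_j(x)^2-\E v(x)^2\Big|
\le\gamma\rho^2 .
\]
\end{corollary}

For an isotropic random unit vector in Euclidean space $\R^N$ we have
$\lambda=1$ and $\rho^2=1/N$, and we recover the familiar sample size
$\gamma^{-2}N\log N$.

\section{Examples}

This section applies Proposition \ref{prop:sampling} to sparse vectors,
low-rank matrices and smooth losses. For the two classical measurement
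ensembles we also prove matching lower bounds.

\subsection{Restricted Isometries}
We treat vectors and matrices together. Let $\mathcal A$ be either the
space of all complex $N\times N$ matrices or its subspace of diagonal
matrices, and let $\|\cdot\|_p$ denote the Schatten norms. In the
diagonal case these are the $\ell_p$ norms of vectors, and rank means
sparsity. Let $X_1,\dots,X_m$ be independent copies of a random element
$X$ of $\mathcal A$ such that
\begin{equation}\label{eq:bos}
\|X\|_\infty\le\kappa,\qquad
\E|\tr(X^*x)|^2=\|x\|_2^2\quad\text{for all }x\in\mathcal A .
\end{equation}
In the diagonal case, \eqref{eq:bos} is the definition of a bounded
orthonormal system. For an integer $1\le s\le N$, the restricted
isometry constant is
\[
\Delta_s:=\sup\Big\{\Big|\frac1m\sum_{j=1}^m|\tr(X_j^*x)|^2-1\Big|:
x\in\mathcal A,\ \operatorname{rank}x\le s,\ \|x\|_2=1\Big\}.
\]

\begin{proposition}[Restricted isometry property]\label{prop:rip}
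Suppose that \eqref{eq:bos} holds, and let
\[
\bar m:=\kappa^2s\,\log(e\kappa^2s)\,\log(eN/s).
\]
Then $\E\Delta_s\le C(\sqrt{\bar m/m}+\bar m/m)$. If
$\gamma\in(0,1)$, $u>0$ and $m\ge C\gamma^{-2}(\bar m+\kappa^2su)$,
then $\Delta_s\le\gamma$ with probability at least $1-2e^{-u}$.
\end{proposition}

For the discrete Fourier transform on any finite abelian group we have
$\kappa=1$, so that $C\gamma^{-2}s\log(es)\log(eN/s)$ rows suffice.

Now let $N=2^\ell$. The \emph{Walsh--Hadamard ensemble} is the diagonal
matrix $X$ with entries $(-1)^{\xi\cdot a}$, $a\in\mathbb F_2^\ell$,
where $\xi$ is uniform on $\mathbb F_2^\ell$. It satisfies
\eqref{eq:bos} with $\kappa=1$. The \emph{Pauli ensemble} is
$X=\sqrt N\,P_\xi$, where $\xi$ is uniform on $\mathbb F_2^{2\ell}$ and
$P_\xi$ runs through the $N^2$ tensor products of $\ell$ Pauli
matrices, in the usual indexing. It satisfies \eqref{eq:bos} on the
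full matrix space with $\kappa^2=N$.

\begin{proposition}[Exact order for Walsh--Hadamard and Pauli
measurements]\label{prop:exact}
Let
\[
m_*:=\begin{cases}
s\log s\,\log(N/s)&\text{for the Walsh--Hadamard ensemble, }
2\le s\le N/2,\\
sN\log N\,\log(N/s)&\text{for the Pauli ensemble, }1\le s\le N/2 .
\end{cases}
\]
Then, for all $m\ge1$,
\[
c\min\big\{1,\sqrt{m_*/m}\big\}\le\E\Delta_s
\le C\big(\sqrt{m_*/m}+m_*/m\big).
\]
\end{proposition}

Thus, for $\gamma$ below an absolute constant, the sample size needed
for $\E\Delta_s\le\gamma$ is of order $m_*/\gamma^2$. The lower bound
uses indicators of subspaces, as in B\l{}asiok et al.\ (2019), and
their matrix analogues, the stabilizer projections.

\subsection{Smooth Losses}
Let $(v,Y)$ be a random pair with $\|v\|_*\le1$. Consider predicting
$Y$ by $v(x)$, $x\in K$, under a loss $\phi(t,y)\ge0$ whose derivative
in $t\in\R$ is $\beta$-Lipschitz. The loss need not be convex. Write
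$\mathcal L(x)=\E\phi(v(x),Y)$ for the risk, and
$\widehat{\mathcal L}(x)$ for its empirical version based on $m$
independent observations.

\begin{corollary}[Uniform deviations for smooth losses]\label{cor:loss}
Suppose that Assumption 1 holds and that, almost surely,
$\phi(v(x),Y)\le b$ for all $x\in K$. Let $0<a\le b$, $u>0$ and
$\Lambda=\beta D^2\log(eb/a)+b(1+u)$. With probability at least
$1-e^{-u}$,
\[
\sup_{x\in K:\,\mathcal L(x)\le a}
|\widehat{\mathcal L}(x)-\mathcal L(x)|
\le C\big(\sqrt{a\Lambda/m}+\Lambda/m\big).
\]
\end{corollary}

The uniform bound of Srebro et al.\ (2010), specialized to these
classes, has $\log^3m$ in place of $\log(eb/a)$. Their result also
covers nonlinear classes, which ours does not.

\section{Conclusion}

This paper proves a sampling inequality for squares of measurements on
any convex set that carries a strongly convex function. In uniformly
convex spaces the inequality is sharp in the convexity constant, the
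effective dimension and the sample size. It gives the optimal general
sample size for restricted isometries from bounded orthonormal systems,
and the exact order for Walsh--Hadamard and Pauli measurements. Our
lower bounds rely on an abundance of subgroups. They do not apply to
the Fourier transform on a cyclic group of prime order, and we do not
determine whether fewer rows suffice there.

\appendix
\section{Proofs}

We use the following known results. Parts (a)--(d) are in Boucheron et
al.\ (2013, Chapters 6, 11 and 12), part (e) is in Talagrand (2021,
Chapter 6), and part (f) is due to Ball et al.\ (1994).

\begin{lemma}\label{lem:known}
(a) (Contraction). If $\psi_1,\dots,\psi_m$ are $a$-Lipschitz and
$T\subset\R^m$ is bounded, then
$\E\sup_{t\in T}\sum_j\eps_j\psi_j(t_j)\le a\,\E\sup_{t\in T}\sum_j\eps_jt_j$.

(b) (Bounded differences). If $F$ is a function of $k$ independent
signs that changes by at most $a$ when one sign is changed, then
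$\Pr(F>\E F+t)\le\exp(-2t^2/(ka^2))$ for $t\ge0$.

(c) (Symmetrization). Let $\xi_1,\dots,\xi_m$ be independent and
identically distributed, let $\mathcal F$ be a countable, uniformly
bounded class of functions, and put $\bar\varphi=\varphi-\E\varphi(\xi_1)$
and $F=\sup_{\varphi\in\mathcal F}|\sum_j\bar\varphi(\xi_j)|$. Then
\[
\tfrac12\E\sup_{\varphi\in\mathcal F}\Big|\sum_j\eps_j\bar\varphi(\xi_j)\Big|
\le\E F\le
2\E\sup_{\varphi\in\mathcal F}\Big|\sum_j\eps_j\varphi(\xi_j)\Big|.
\]

(d) (Talagrand's inequality). If in (c) we have $|\bar\varphi|\le b$ and
$\E\bar\varphi(\xi_1)^2\le a^2$ for all $\varphi\in\mathcal F$, then
$F\le2\E F+C(a\sqrt{mu}+bu)$ with probability at least $1-e^{-u}$.

(e) (Minoration). If $t^1,\dots,t^M\in\R^m$ have entries bounded by $b$
in absolute value and pairwise Euclidean distances at least $a$, then
\[
\E\max_{i\le M}\sum_j\eps_jt^i_j\ge c\min\{a\sqrt{\log M},\,a^2/b\}.
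\]

(f) For $1<p\le2$, the Schatten $p$-norm satisfies \eqref{eq:uc} with
$\lambda^2=1/(p-1)$.
\end{lemma}

All the processes below are continuous in $x$, so their suprema can be
taken over countable sets.

\subsection{Proof of Proposition \ref{prop:basic}}
Let $x=g(w)$ and $z\in K$. Compare the value of $w-R$ at $x$ with its
value at $(1-\theta)x+\theta z$, apply Assumption 1, divide by $\theta$
and let $\theta\downarrow0$. This gives
\[
w(z)-R(z)\le R^*(w)-\tfrac12\|z-x\|^2 .
\]
Adding $v(z)=v(x)+v(z-x)$ and using
$v(z-x)-\frac12\|z-x\|^2\le\frac12\|v\|_*^2$ proves claim (1).

For claim (2), put $v=\sum_{j\in I}\eps_jv_j$ and let $t>0$. We have
$R^*(0)\le0$. Applying claim (1) to one summand at a time, and noting
that each linear term has mean zero, we get $\E R^*(tv)\le t^2|I|/2$.
Since $t\max_Kv\le R^*(tv)+D^2$, it follows that
$\E\max_Kv\le t|I|/2+D^2/t$. Optimizing over $t$ proves the claim.

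For claim (3), consider the potential $\Phi(w)=R(x)+R^*(w)-w(x)$. It is
nonnegative by the definition of $R^*$, and $\Phi(0)\le D^2$. By claim
(1),
\[
\Phi(w_i)\le\Phi(w_{i-1})-\alpha_iv_{j_i}(x-g(w_{i-1}))+\tfrac12\alpha_i^2
\le\Phi(w_{i-1})-\tfrac12\alpha_i^2 .
\]
Summing over $i$ gives the result. $\square$

\subsection{Proof of Proposition \ref{prop:code}}
When the correction $(j,\tau)$ is made in stage $n$, the Lipschitz
property of $h_j$ gives
\[
\tau\,v_j(x-g(w))\ge|f_j(x)-f_j(g(w))|>\delta_n .
\]
Proposition \ref{prop:basic}(3) therefore applies to the whole sequence
of corrections, with $\alpha=\tau\delta_n$ in stage $n$. This proves
claim (1).

For $n\ge1$, claim (2) is the stopping rule. For $n=0$ it holds because
$|f_j(x)|\le r=\delta_0$.

Each correction in stage $i$ is drawn uniformly from more than
$m\eta_i$ indices. Its sign and the decision to stop are determined by
$x$ and the past. Hence $Q_x(\omega^n)\le\prod_{i\le n}(m\eta_i)^{-k_i}$,
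and dividing by $\Pi(\omega^n)$ gives claim (3).

For claim (4), note that $\log(4/\eta_i)\le3(i+L)$. Claim (1) gives
$\sum_{i\le n}k_i\le2D^2/\delta_n^2$, and \eqref{eq:single} follows.
For $i\le n_0$ we have $\log(4/\eta_i)\le6L$ by \eqref{eq:n0}.
Exchanging the order of summation,
\[
\sum_{n=1}^{n_0}\delta_n^2H_n
\le r^2\sum_{n\ge1}n4^{-n}+6L\sum_{i\ge1}k_i\sum_{n\ge i}\delta_n^2
\le r^2+8L\sum_{i\ge1}k_i\delta_i^2\le r^2+16LD^2 .\quad\square
\]

\subsection{Proof of Proposition \ref{prop:main}}
We first bound the contribution of a fixed set of indices on which the
summands are uniformly small.

\begin{lemma}\label{lem:block}
Let $I\subset\{1,\dots,m\}$ and $b>0$, and let $\psi_j:\R\to[0,b^2]$,
$j\in I$, be $2b$-Lipschitz. There is a nonnegative function $Z$ of the
signs, with $\E e^{Z^2}\le3$, such that
\[
\max_{z\in K}\Big|\sum_{j\in I}\eps_j\psi_j(v_j(z))\Big|
\le b\sqrt{|I|}\,(3D+2bZ).
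\]
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{lem:block}.} If $I$ is empty, take
$Z=0$. Otherwise let $F_\pm=\max_{z\in K}\pm\sum_{j\in I}\eps_j\psi_j(v_j(z))$.
By Lemma \ref{lem:known}(a) and Proposition \ref{prop:basic}(2),
\[
\E F_\pm\le2bD\sqrt{2|I|}\le3bD\sqrt{|I|}.
\]
Changing one sign changes $F_\pm$ by at most $2b^2$. Put
\[
Z=\frac{\big(\max\{F_+,F_-\}-3bD\sqrt{|I|}\big)_+}{2b^2\sqrt{|I|}} .
\]
Lemma \ref{lem:known}(b) gives $\Pr(Z^2>t)\le2e^{-2t}$, and so
$\E e^{Z^2}=1+\int_0^\infty e^t\Pr(Z^2>t)\,dt\le3$. $\square$

\medskip
The proof of the proposition has five steps.

\emph{Step 1: sets determined by a record.} Given a sequence of lists
$\omega_1,\omega_2,\dots$, define for each $j$
\begin{align*}
\nu(j)&:=\min\big(\{n\ge1:|y_j^n|>2\delta_n\}\cup\{n_0\}\big),\\
\nu'(j)&:=\inf\{n\ge\nu(j):|y_j^n-y_j^{n-1}|>3\delta_n\},
\end{align*}
with $\inf\emptyset=\infty$. Let $I_n=\{j:\nu(j)=n\}$ and
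$J_n=\{j:\nu'(j)=n\}$. The sets $I_1,\dots,I_{n_0}$ partition
$\{1,\dots,m\}$. The sets $I_n$ and $J_n$, and the values $\nu(j)$ for
$j\in J_n$, depend only on the record $\omega^n$. The same is therefore
true, for fixed signs, of
\begin{align*}
A_n&:=\max_{z\in K}\Big|\sum_{j\in I_n}\eps_j
\min\{f_j(z)^2,100\delta_n^2\}\Big|,\\
A_n'&:=\max_{z\in K}\Big|\sum_{j\in J_n}\eps_j
\big(f_j(z)^2-100\delta_{\nu(j)}^2\big)_+\Big|.
\end{align*}
For each fixed record we apply Lemma \ref{lem:block} twice. For $A_n$ we
take $b=10\delta_n$ and $\psi_j=\min\{|h_j|,b\}^2$. For $A_n'$ we take
$b=r$ and $\psi_j=(\min\{|h_j|,r\}^2-100\delta_{\nu(j)}^2)_+$. We obtain
variables $Z_n=Z_n(\eps,\omega^n)$ and $Z_n'=Z_n'(\eps,\omega^n)$ with
$\E e^{Z_n^2}\le3$ and $\E e^{Z_n'^2}\le3$ such that
\begin{equation}\label{eq:blocks}
A_n\le10\delta_n\sqrt{|I_n|}\,(3D+20\delta_nZ_n),\qquad
A_n'\le r\sqrt{|J_n|}\,(3D+2rZ_n').
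\end{equation}

\emph{Step 2: change of measure.} Define the following function of the
signs:
\[
W:=\sum_{n\ge1}2^{-n}\sum_{\omega^n}\Pi(\omega^n)
\big(e^{Z_n^2}+e^{Z_n'^2}\big),\qquad U:=\log W .
\]
Then $W\ge2$ and $\E W\le6$. Hence $U$ is finite and positive, and
$\Pr(U>u)\le6e^{-u}$ by Markov's inequality.

From now on we fix the signs and a point $x\in K$. Under $Q_x$, the
random variable
\[
\sum_{n\ge1}2^{-n}\frac{\Pi(\omega^n)}{Q_x(\omega^n)}
\big(e^{Z_n^2}+e^{Z_n'^2}\big)
\]
has mean at most $W$. There is therefore a run of the procedure for $x$
on which it is at most $W$, and we fix such a run. By Proposition
\ref{prop:code}(3),
\begin{equation}\label{eq:Z}
\max\{Z_n^2,Z_n'^2\}\le H_n+n+U\qquad\text{for all }n\ge1 .
\end{equation}

\emph{Step 3: decomposition.} For large $n$ we have $m\eta_n<1$, so
Proposition \ref{prop:code}(2) implies that $y_j^n\to f_j(x)$ for every
$j$. Suppose that $\nu'(j)=\infty$, and write $\nu=\nu(j)$. We have
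$|y_j^{\nu-1}|\le2\delta_{\nu-1}=4\delta_\nu$, by the definition of
$\nu$ if $\nu\ge2$ and because $y_j^0=0$ if $\nu=1$. Consequently
\[
|f_j(x)|\le|y_j^{\nu-1}|+\sum_{n\ge\nu}|y_j^n-y_j^{n-1}|
\le4\delta_\nu+6\delta_\nu=10\delta_\nu .
\]
Thus, in the identity
\[
f_j(x)^2=\min\{f_j(x)^2,100\delta_{\nu(j)}^2\}
+\big(f_j(x)^2-100\delta_{\nu(j)}^2\big)_+,
\]
the second term vanishes unless $j$ belongs to some $J_n$. It follows
that
\begin{equation}\label{eq:decomposition}
\Big|\sum_{j=1}^m\eps_jf_j(x)^2\Big|
\le\sum_{n=1}^{n_0}A_n+\sum_{n\ge1}A_n' .
\end{equation}

\emph{Step 4: the first sum.} Let $n<n_0$ and $j\in I_n$. Then
$|y_j^n|>2\delta_n$, so either $|f_j(x)|>\delta_n$ or
$|f_j(x)-y_j^n|>\delta_n$. The second alternative holds for at most
$m\eta_n$ indices, and $m\eta_n\delta_n^2=64^{-n}\sigma^2$. Hence
\[
\delta_n^2|I_n|\le\sum_{j\in I_n}f_j(x)^2+64^{-n}\sigma^2 .
\]
For $n=n_0$ we have $\delta_n^2|I_n|\le\sigma^2$ by \eqref{eq:n0}. The
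sets $I_n$ are disjoint, so
\begin{equation}\label{eq:energy}
\sum_{n=1}^{n_0}\delta_n^2|I_n|\le S(x)^2+2\sigma^2 .
\end{equation}
By \eqref{eq:Z} and \eqref{eq:shared},
\begin{equation}\label{eq:cost}
\sum_{n=1}^{n_0}\delta_n^2Z_n^2\le16LD^2+r^2(2+U).
\end{equation}
We combine \eqref{eq:blocks}, \eqref{eq:energy} and \eqref{eq:cost} by
the Cauchy--Schwarz inequality. Since $n_0\le L$, we get
\[
\sum_{n=1}^{n_0}A_n\le10\sqrt{S(x)^2+2\sigma^2}\,
\Big(3D\sqrt L+20\sqrt{16LD^2+r^2(2+U)}\Big).
\]

\emph{Step 5: the second sum.} If $j\in J_n$, then
$|y_j^n-y_j^{n-1}|>\delta_n+\delta_{n-1}$. So either
$|f_j(x)-y_j^n|>\delta_n$ or $|f_j(x)-y_j^{n-1}|>\delta_{n-1}$, and
Proposition \ref{prop:code}(2) gives
\[
r^2|J_n|\le r^2m(\eta_n+\eta_{n-1})=17\cdot16^{-n}\sigma^2 .
\]
By \eqref{eq:Z} and \eqref{eq:single},
$r^2Z_n'^2\le6(n+L)4^nD^2+r^2(2n+U)$. Substituting in
\eqref{eq:blocks},
\[
\sum_{n\ge1}A_n'\le C\sigma\sum_{n\ge1}
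\Big(2^{-n}D\sqrt{n+L}+4^{-n}r\sqrt{2n+U}\Big)
\le C\sigma\big(D\sqrt L+r\sqrt{1+U}\big).
\]
Steps 4 and 5 and \eqref{eq:decomposition} give \eqref{eq:main} at the
point $x$. Since $U$ does not depend on $x$, the proof is complete.
$\square$

\subsection{Proof of Proposition \ref{prop:sharp}}
On $\R^{kd}$ define $\|x\|^2=\|x\|_\infty^2+\|x\|_2^2/k$. The first term
is convex, and the second satisfies the parallelogram law. Moreover,
$\|z\|_2^2/k\ge\|z\|^2/(k+1)$ for all $z$. Hence \eqref{eq:uc} holds
with $\lambda^2=k+1$.

Let $v_1,\dots,v_m$ be the $kd$ coordinate functionals, each repeated
$\mu$ times. They have dual norm at most one, and on the unit ball
$\sum_jv_j(x)^2=\mu\|x\|_2^2\le k\mu=\sigma^2$.

Split the coordinates into $k$ groups of size $d$. In each group choose
the coordinate whose $\mu$ signs have the largest sum. Let $x$ equal
$2^{-1/2}$ on the $k$ chosen coordinates and zero elsewhere, so that
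$\|x\|=1$. By Lemma \ref{lem:known}(e) with $M=d$, $a^2=2\mu$ and $b=1$,
the largest sum in a group has mean at least $c\sqrt{\mu\log d}$. The
expected supremum is therefore at least $ck\sqrt{\mu\log d}$, which is
of the order claimed. $\square$

\subsection{Proof of Proposition \ref{prop:sampling} and Corollary
\ref{cor:loss}}
We apply Proposition \ref{prop:main} conditionally on $f_1,\dots,f_m$,
with $\sigma=\rho\sqrt m$. On $T$ we have $S(x)^2\le m(\rho^2+\Delta)$.
Also, the conditional mean of $\sqrt{1+U}$ is at most $C$. By Lemma
\ref{lem:known}(c) and Jensen's inequality,
\[
\E\Delta\le C\sqrt{\Lambda_0/m}\,\big(\rho+\sqrt{\E\Delta}\big).
\]
Since $\Delta\le r^2$, we can solve this inequality for $\E\Delta$,
which gives the first claim. The centered summands are bounded by $r^2$
and have variance at most $r^2\rho^2$. The second claim thus follows
from Lemma \ref{lem:known}(d).

For the corollary, fix $y$ and write $\phi=\phi(\cdot,y)$. Smoothness
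gives
\[
0\le\phi\big(t-\phi'(t)/\beta\big)\le\phi(t)-\phi'(t)^2/(2\beta).
\]
Hence $\sqrt{2(\phi+\alpha)/\beta}$ is $1$-Lipschitz for every
$\alpha>0$, and so is its limit $h=\sqrt{2\phi/\beta}$. Now apply the
proposition with $r^2=2b/\beta$, $\rho^2=2a/\beta$ and
$T=\{x\in K:\mathcal L(x)\le a\}$, and multiply by $\beta/2$. $\square$

\subsection{Proof of Proposition \ref{prop:rip}}
Testing \eqref{eq:bos} on a diagonal matrix unit shows that
$\kappa\ge1$. Let $q=2\log(eN/s)\ge2$ and $p=q/(q-1)$. We view
$\mathcal A$ as a real space, and put
\[
\|x\|=\kappa N^{1/q}\|x\|_p,\qquad
K=\{x\in\mathcal A:\|x\|_1\le\sqrt s,\ \|x\|_2\le1\},\qquad
R(x)=\frac{q-1}2\|x\|^2 .
\]
The set $K$ contains every $x$ with rank at most $s$ and $\|x\|_2=1$.

Since $1/(p-1)=q-1$, Lemma \ref{lem:known}(f) shows that $R$ satisfies
the inequality in Assumption 1. On $K$, H\"older's inequality gives
$\|x\|_p\le\|x\|_1^{1-2/q}\|x\|_2^{2/q}$, so that
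$\|x\|_p^2\le s^{1-2/q}$. Hence
\[
R(x)\le\frac q2\,\kappa^2s\,(N/s)^{2/q}\le e\kappa^2s\log(eN/s)=:D^2 .
\]

The real and imaginary parts of $x\mapsto\tr(X^*x)$ have dual norm at
most one, because $\|X\|_q\le\kappa N^{1/q}$. On $K$ they are bounded by
$r=\kappa\sqrt s$ and have second moment at most $\rho^2=1$. With these
values, $\Lambda_u\le C(\bar m+\kappa^2su)$. Applying Proposition
\ref{prop:sampling} to each of the two parts and adding the errors
proves both claims. $\square$

\subsection{Proof of Proposition \ref{prop:exact}}
In the stated ranges $\bar m\le Cm_*$, so the upper bound follows from
Proposition \ref{prop:rip}. The lower bound rests on the next lemma.

\begin{lemma}\label{lem:subgroups}
Let $\xi_1,\xi_2,\dots$ be independent and uniform on a finite group,
and let $G_1,\dots,G_M$ be $M\ge2$ distinct subgroups, all of index $t$.
Then
\[
e_m:=\E\max_{i\le M}\Big|\frac tm\sum_{j=1}^m1\{\xi_j\in G_i\}-1\Big|
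\ge c\min\big\{1,\sqrt{t\log M/m}\big\}.
\]
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{lem:subgroups}.} First let
$m\ge m_0:=\lceil24t\log M\rceil$. Two distinct subgroups of the same
size share at most half of their elements, so their symmetric
difference has probability at least $1/t$. By the Chernoff bound for
the binomial law, it contains fewer than $m/(2t)$ sample points with
probability at most $e^{-m/(8t)}\le M^{-3}$. Hence, with probability at
least $1/2$, the $M$ vectors $(t1\{\xi_j\in G_i\})_{j\le m}$ have
pairwise Euclidean distances at least $\sqrt{tm/2}$.

On this event, Lemma \ref{lem:known}(e) with $b=t$ gives
\[
\E_\eps\max_{i\le M}\sum_{j=1}^m\eps_j\big(t1\{\xi_j\in G_i\}-1\big)
\ge c\sqrt{tm\log M}.
\]
Here subtracting $1$ has no effect, since $\sum_j\eps_j$ has mean zero
and does not depend on $i$. Off this event the left side is
nonnegative. The first inequality in Lemma \ref{lem:known}(c) now gives
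$e_m\ge c\sqrt{t\log M/m}$.

Finally, a mean of $m+1$ terms is the average of its leave-one-out
means, so $e_{m+1}\le e_m$ by convexity. For $m<m_0$ we thus have
$e_m\ge e_{m_0}\ge c$. $\square$

\medskip
Let $k=\lfloor\log_2s\rfloor$, so that $s/2\le2^k\le s$ and
$\ell-k\ge\log_2(N/s)\ge1$.

\emph{The Walsh--Hadamard ensemble.} Let $V\subset\mathbb F_2^\ell$ be a
subspace of dimension $k\ge1$. The vector $x=2^{-k/2}1_V$ is $s$-sparse,
has $\|x\|_2=1$, and satisfies
\[
|\tr(X^*x)|^2=2^k\,1\{\xi\in V^\perp\}.
\]
The subgroups $V^\perp$ are distinct and have index $t=2^k$. There are
$M\ge2^{k(\ell-k)}$ of them. Thus $t\log M\ge cm_*$, and Lemma
\ref{lem:subgroups} gives the claim.

\emph{The Pauli ensemble.} Recall that $P_\xi P_{\xi'}$ is a unimodular
multiple of $P_{\xi+\xi'}$, that $P_\xi$ and $P_{\xi'}$ commute exactly
when $\xi$ and $\xi'$ are orthogonal for the standard symplectic form
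on $\mathbb F_2^{2\ell}$, and that $\tr(P_\xi P_{\xi'})=N1\{\xi=\xi'\}$.
Let $G$ be an isotropic subspace of dimension $a=\ell-k$, with basis
$\zeta_1,\dots,\zeta_a$. Then
\[
\Theta=\prod_{i=1}^a\frac{I+P_{\zeta_i}}2=2^{-a}\sum_{\zeta\in G}\pm P_\zeta
\]
is an orthogonal projection of rank $2^k\le s$. The matrix
$x=2^{-k/2}\Theta$ has $\|x\|_2=1$ and satisfies
\[
|\tr(X^*x)|^2=2^kN\,1\{\xi\in G\},
\]
and $G$ has index $t=2^kN$. Counting ordered bases, the number of such
subspaces is
\[
M=\prod_{i=0}^{a-1}\frac{2^{2\ell-i}-2^i}{2^a-2^i}
\ge\prod_{i=0}^{a-1}2^{2\ell-a-i}\ge2^{a(\ell+1)/2}.
\]
Again $t\log M\ge cm_*$, and Lemma \ref{lem:subgroups} gives the claim.
$\square$

\end{document}
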